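\documentclass{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newcommand{\pc}{\vec p_c}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title{Forward growth of transitive digraphs and the phase transition in oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Oriented percolation on a locally finite vertex-transitive digraph has critical probability less than $1$ if and only if the number of vertices reachable in $n$ steps is not $O(n)$. This is the directed form of the Benjamini--Schramm conjecture on $p_c<1$, and it holds without any assumption of unimodularity or strong connectivity. We also characterize $p_c<1$ for quasi-transitive digraphs, and show that the thresholds of Cayley digraphs have a gap at $1$. The main tool is a structure theorem for transitive digraphs of subexponential forward growth.
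\end{abstract}

\section{Introduction}
Let $X$ be a directed graph that looks the same from every vertex, and keep each arc independently with probability $p$. Is there some $p<1$ for which an infinite directed path survives? Write $\pc(X)$ for the critical value of $p$, and $b(n)$ for the number of vertices that can be reached from a given vertex in at most $n$ steps. We show that the answer depends only on $b$.

\begin{Theorem}\label{thm:main}
Let $X$ be a locally finite vertex-transitive digraph. Then $\pc(X)<1$ if and only if $b(n)/n$ is unbounded.
\end{Theorem}

Corollary~\ref{cor:quasi} extends this to all quasi-transitive digraphs. For Cayley digraphs the bound is uniform.

\begin{Theorem}\label{thm:gap}
There is $\varepsilon>0$ with the following property. If $\Gamma$ is a group that is not virtually cyclic and $S$ is a finite set generating $\Gamma$ as a group, then the digraph with arcs $g\to gs$ \textup{(}$g\in\Gamma$, $s\in S$\textup{)} has $\pc\le1-\varepsilon$.
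\end{Theorem}

\subsection{A structure theorem}
The undirected geometry of $X$ does not determine whether $\pc(X)<1$. If all edges of the $3$-regular tree are oriented towards a fixed end, we get a transitive digraph whose underlying graph grows exponentially, while $b(n)=n+1$ and $\pc=1$. In this example the in-degree differs from the out-degree, which can only happen when the automorphism group is not unimodular.

Most of our work concerns such groups. We show that if $b$ is subexponential, then the automorphism group becomes unimodular after dividing by a normal subgroup that is a union of compact groups. The idea is to consider the automorphisms that fix a random directed path from some point on. As a consequence (Theorem~\ref{thm:structure}), superlinear forward growth always comes from exponential growth or from a quotient of superlinear growth in which in-degrees equal out-degrees. Each of these produces percolation.

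\subsection{Related results}
Benjamini and Schramm \cite{BS96} conjectured that $p_c<1$ for the undirected Cayley graphs of all groups that are not virtually cyclic. Lyons \cite{Lyo95} had treated exponential growth, and Raoufi and Yadin \cite{RY17} later treated groups that map onto $\Z$. The conjecture was proved, for all quasi-transitive graphs of superlinear growth, by Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY20}. Panagiotis and Severo \cite{PS23} established the gap at $1$ for undirected Cayley graphs. Easo, Severo and Tassion \cite{EST24} showed that if undirected percolation occurs uniformly over the vertices, then the number of minimal cutsets of size $n$ around a vertex is at most exponential in $n$. We use the last three results. In particular, the case of equal in- and out-degrees, including Theorem~\ref{thm:gap}, is a short deduction from them.

Oriented percolation on $\Z^d$ is classical; see \cite{GM18,HS21} for general neighbourhoods. Benjamini and Schramm \cite{BS22} studied oriented paths in the Heisenberg group. We know of no earlier treatment of general transitive digraphs.

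\section{Notations}\label{sec:notations}
Digraphs have finite in- and out-degrees and may have loops and parallel arcs. A digraph is \emph{simple} if it has no parallel arcs, and \emph{Eulerian} if in-degree equals out-degree at each vertex. Its underlying multigraph has one edge for each arc. The word \emph{connected}, the distance $\dist$ and the edge boundary $\partial A$ refer to this multigraph. We say that $X$ has \emph{superlinear undirected growth} if the size of the $\dist$-ball of radius $n$ is not $O(n)$.

We write $d(x,y)$ for the least length of a directed path from $x$ to $y$, and put
\[D(x)=\{y\mid d(x,y)<\infty\},\qquad b_x(n)=|\{y\mid d(x,y)\le n\}|.\]
In a transitive digraph $b=b_x$ is submultiplicative, so $\lambda=\lim b(n)^{1/n}$ exists and $b(n)\ge\lambda^n$. The forward growth is \emph{exponential} if $\lambda>1$, and \emph{subexponential} otherwise. A digraph is \emph{quasi-transitive} if $\Aut(X)$ has finitely many orbits of vertices. It is then called \emph{irreducible} if every $D(x)$ meets every orbit. Transitive digraphs are irreducible. For $N\le\Aut(X)$, the quotient $N\backslash X$ is the simple digraph on the $N$-orbits, with an arc $Nx\to Ny$ whenever $X$ has an arc from $x$ into $Ny$.

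Under $\Prob_p$ each arc is open with probability $p$, independently. The threshold $\pc(X)$ is the infimum of those $p$ for which, with positive probability, some vertex reaches infinitely many vertices along open directed paths. It is $1$ if there is no such $p$.

We say that $H$ \emph{acts properly} on a digraph if $H$ is a second countable, totally disconnected, locally compact group acting by automorphisms with compact open vertex stabilizers. For connected $X$, the group $\Aut(X)$ with the topology of pointwise convergence on vertices acts properly. For a finite nonempty set $A$ of vertices, $H_A$ is its pointwise stabilizer and $m(A)$ is the left Haar measure of $H_A$. There is a continuous homomorphism $\Delta:H\to\mathbb{R}_{>0}$ with $m(gA)=\Delta(g)m(A)$. It is trivial on compact subgroups, and $H$ is \emph{unimodular} if $\Delta\equiv1$. Note that
\begin{equation}\label{eq:orbit}
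|H_Ay|=m(A)/m(A\cup\{y\}).
\end{equation}

A locally compact group is \emph{locally elliptic} if each of its compact subsets lies in a compact subgroup. We use two facts due to Platonov (see \cite[Section 4.D]{CH16}). First, if $N$ is closed and normal in $H$ and both $N$ and $H/N$ are locally elliptic, then so is $H$. Second, $H$ has a largest closed normal locally elliptic subgroup $W$, its \emph{locally elliptic radical}. Hence the radical of $H/W$ is trivial.

\section{A structure theorem for quasi-transitive digraphs}
We begin with two standard observations.

\begin{Proposition}\label{prop:modular}
Let $H$ act properly and transitively on a simple digraph $Y$.
\begin{enumerate}
\item If $H$ is unimodular, then $Y$ is Eulerian.
\item If $Y$ has subexponential forward growth, then $m(y)\ge m(x)$ for every arc $x\to y$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The orbit of an arc $x\to y$ contributes $|H_xy|$ to each out-degree and $|H_yx|$ to each in-degree. By \eqref{eq:orbit} these numbers agree when $m(x)=m(y)$, which proves (1). For (2), write $y=gx$. Each vertex of $H_xg^nx$ is reachable from $x$ in $n$ steps, so $b(n)\ge m(x)/m(g^nx)=\Delta(g)^{-n}$. Hence $\Delta(g)\ge1$.
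\end{proof}

\begin{Proposition}\label{prop:closure}
In a totally disconnected locally compact group, the closure $N$ of an increasing union $N_0$ of compact subgroups is locally elliptic.
\end{Proposition}
\begin{proof}
Let $C\subseteq N$ be compact and let $L$ be a compact open subgroup of $N$. Enlarging $C$, assume $L\subseteq C=C^{-1}=LCL$. Since $N_0$ is dense, $C=FL$ for a finite $F\subseteq N_0$. Then $LF\subseteq FL$, so $C^n\subseteq F^nL$ and $\langle C\rangle\subseteq\langle F\rangle L$. As $F$ lies in a compact subgroup, the open subgroup $\langle C\rangle$ of $N$ is compact.
\end{proof}

The next result is the main step. The subgroup it constructs is a random analogue of the contraction groups in \cite{BW04}. Its normality comes from the entropy argument of Avez and of Kaimanovich and Vershik (see \cite{KV83}).

\begin{Proposition}\label{prop:main}
Let $H$ act properly and transitively on a connected simple digraph $Y$ of subexponential forward growth. If $H$ is not unimodular, then its locally elliptic radical is nontrivial.
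\end{Proposition}
\begin{proof}
Since $\Delta\not\equiv1$, the function $m$ is not constant on vertices. By connectivity and Proposition~\ref{prop:modular}, it is nondecreasing along all arcs and increases along some arc. Let $Z=(Z_0,Z_1,\ldots)$ be the random walk that follows a uniformly chosen outgoing arc at each step. By transitivity,
\[\delta=\Exp\log\frac{m(Z_1)}{m(Z_0)}>0.\]
For an infinite directed path $\gamma$, let $N(\gamma)$ be the closure of $\bigcup_n\bigcap_{i\ge n}H_{\gamma_i}$. This group is locally elliptic by Proposition~\ref{prop:closure}. It does not change when an initial segment of $\gamma$ is deleted, and $N(g\gamma)=gN(\gamma)g^{-1}$.

\emph{Step 1: $N(Z)$ is nontrivial with positive probability.} Write $Z_{[i,j]}=\{Z_i,\ldots,Z_j\}$ and put $a_n=\Exp\log\big(m(Z_0)/m(Z_{[0,n]})\big)$. The sequence $a_n$ is nondecreasing. The ratio in its definition is unchanged when the path is translated by $H$, so also $a_n=\Exp\log\big(m(Z_1)/m(Z_{[1,n+1]})\big)$. Therefore
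\[\Exp\log\frac{m(Z_{[1,n+1]})}{m(Z_{[0,n+1]})}=-a_n+\delta+a_{n+1}\ge\delta.\]
By \eqref{eq:orbit}, the ratio on the left is the size of the orbit of $Z_0$ under $H_{Z_{[1,n+1]}}$. This is at most the in-degree $k$ of $Y$. Thus $k\ge2$, and the compact set $H_{Z_{[1,n+1]}}\setminus H_{Z_0}$ is nonempty with probability at least $\delta/\log k$. These sets decrease with $n$. So with probability at least $\delta/\log k$ they have a common element, which is a nontrivial element of $N(Z)$.

\emph{Step 2: a zero--one law.} Let $E$ be a Borel set of paths such that membership in $E$ is unaffected by deleting an initial segment. Let $e_n$ be the Shannon entropy of $Z_n$. It does not depend on the starting vertex, and $e_n\le\log b(n)=o(n)$. Fix $j$. By the Markov property, for $n\ge j$ the mutual information satisfies
\[I\big((Z_1,\ldots,Z_j);\mathbf 1_E\big)\le I\big((Z_1,\ldots,Z_j);Z_n\big)=e_n-e_{n-j}.\]
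The right side has lower limit $0$ as $n\to\infty$. Hence $E$ is independent of every initial segment of $Z$, and its probability $f(x)$ for the walk started at $x$ is $0$ or $1$. Since $f(x)$ is the average of $f$ over the out-neighbours of $x$, it takes the same value at both ends of each arc. So $f$ is constant.

\emph{Step 3: normality.} The group $H$ has a countable base of compact open sets. For such a set $O$, compactness shows that $N(\gamma)$ meets $O$ if and only if, for some $n$ and all $j\ge n$, an element of $O$ fixes $\gamma_n,\ldots,\gamma_j$. This is a Borel condition, and Step 2 applies to it. A closed set is determined by the basic open sets it meets. Thus there is a single closed subgroup $N$ such that $N(Z)=N$ almost surely, for every starting vertex. For $g\in H$, the path $gZ$ is the walk started at $gZ_0$, so $gNg^{-1}=N$. The group $N$ is locally elliptic, and it is nontrivial by Step 1.
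\end{proof}

For the rest of this section, $X$ is a connected irreducible quasi-transitive digraph with a base vertex $o$. Put
\[G=\Aut(X),\qquad U=G_o,\qquad P=\{g\in G\mid go\in D(o)\}.\]
Then $P$ is a submonoid of $G$ containing $U$. By irreducibility there is $r$ such that for every vertex $x$ we can find $f,g\in G$ with
\begin{equation}\label{eq:near}
d(fo,x)\le r,\qquad d(x,go)\le r.
\end{equation}
Let $Q=\{g\mid\dist(o,go)\le2r+1\}$. This compact set generates $G$, and the $\dist$-ball of radius $n$ about $o$ lies within distance $r$ of $Q^no$.

For a finite $S\subseteq P$, let $X_S$ be the simple digraph on $Go$ with arcs $go\to gso$ ($g\in G$, $s\in S$). The group $G$ acts properly and transitively on $X_S$.

\begin{Proposition}\label{prop:generate}
The monoid $P$ generates $G$ as a group, and $X_S$ is connected for some finite $S\subseteq P$.
\end{Proposition}
\begin{proof}
For a vertex $x$, let $T(x)=\{g\mid go\in D(x)\}$. By \eqref{eq:near}, this set is nonempty and contained in $fP$ for some $f$, so it determines a left coset of $\langle P\rangle$. If $x\to y$ is an arc then $T(y)\subseteq T(x)$. By connectivity the coset is the same for all $x$. Since $g\in T(go)$ for every $g$, we get $\langle P\rangle=G$. The open subgroups $\langle U,S\rangle$ therefore form a directed cover of $G$. One of them contains $Q$ and so equals $G$. For this $S$, the digraph $X_S$ is connected.
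\end{proof}

We next identify the digraphs that behave like the tree in the introduction. The argument is a variant of Milnor's finite generation argument \cite{Mil68}.

\begin{Proposition}\label{prop:linear}
Let $h:G\to\Z$ be a continuous surjective homomorphism with locally elliptic kernel $K$. If $h\ge0$ on $P$ and $G=PP^{-1}$, then $b_o(n)=O(n)$.
\end{Proposition}
\begin{proof}
Choose $t$ with $h(t)=1$, and let $c=\max_Q|h|$. The elements $t^j(qt^{-h(q)})t^{-j}$, with $q\in Q$ and $0\le j\le c$, form a compact subset of $K$ containing $U$. They generate a compact open subgroup $L$. Put $L_j=t^jLt^{-j}$. We claim that
\begin{equation}\label{eq:cone}
g\in\langle L_0,\ldots,L_{h(g)}\rangle\,t^{h(g)}\quad\text{and}\quad h(g)\le c\,d(o,go)\qquad\text{for all }g\in P.
\end{equation}
This is clear if $g\in U$. Otherwise take a shortest directed path $o=x_0,\ldots,x_n=go$, and choose $f_i,g_i$ for $x_i$ as in \eqref{eq:near}, with $g_0=1$ and $g_n=g$. The elements $q_i=g_i^{-1}g_{i+1}$ and $f_i^{-1}g_i$ lie in $Q$. In particular $h(g)\le cn$. The elements $g_i$ and $f_i^{-1}g$ lie in $P$, so $h_i=h(g_i)$ satisfies
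\[0\le h_i\le h(f_i)+c\le h(g)+c.\]
Writing $g_i=k_it^{h_i}$, we have
\[k_i^{-1}k_{i+1}=t^{h_i}\big(q_it^{-h(q_i)}\big)t^{-h_i}\in L_j,\qquad\text{where } j=\max(h_i-c,0)\le h(g).\]
Multiplying these elements proves \eqref{eq:cone}.

Each element of $K$ has the form $g'g^{-1}$ with $g,g'\in P$ and $h(g)=h(g')$. By \eqref{eq:cone}, $K=\langle L_0,L_1,\ldots\rangle$. Conjugating by $t$ gives $K=\langle L_1,L_2,\ldots\rangle$, so by compactness $L_0\le\langle L_1,\ldots,L_j\rangle$ for some $j\ge1$. The open subgroup $M=\langle L_0,\ldots,L_{j-1}\rangle$ is compact, and $M\le tMt^{-1}$. It follows that $L_i\le t^\ell Mt^{-\ell}$ for $0\le i\le\ell$. Now \eqref{eq:cone} shows that $g\in t^{h(g)}M$ for all $g\in P$.

Finally, if $d(o,x)\le n$, then $d(x,go)\le r$ for some $g\in P$ with $h(g)\le c(n+r)$. There are at most $(c(n+r)+1)|Mo|$ such vertices $go$, and $X$ has bounded degree.
\end{proof}

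Combining these propositions gives the structure theorem.

\begin{Theorem}\label{thm:structure}
Let $X$ be a connected irreducible quasi-transitive digraph with $b_o(n)/n$ unbounded. Then for some finite $S\subseteq P$, one of the following holds.
\begin{enumerate}
\item $X_S$ has exponential forward growth.
\item For some closed normal subgroup $N$ of $G$, the transitive digraph $N\backslash X_S$ is connected, Eulerian, and of superlinear undirected growth.
\end{enumerate}
\end{Theorem}
\begin{proof}
Assume that (1) fails for all $S$. Proposition~\ref{prop:modular}, applied to $X_{\{g\}}$, shows that $h=\log\Delta$ satisfies $h(g)\ge0$ for $g\in P$. Moreover, $aP\cap bP\neq\varnothing$ for all $a,b\in P$. Indeed, otherwise, since $PU=P$, the $2^n$ words of length $n$ in $a,b$ would send $o$ to distinct vertices, and $X_{\{a,b\}}$ would satisfy (1). Thus $P^{-1}P\subseteq PP^{-1}$, so $PP^{-1}$ is a subgroup. By Proposition~\ref{prop:generate}, $G=PP^{-1}$.

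Fix $S$ with $X_S$ connected. Suppose first that $G$ is unimodular, so that $X_S$ is Eulerian. The set $Q^no$ lies in a ball of radius $O(n)$ of $X_S$, and $b_o(n)=O(|Q^no|)$. Hence (2) holds with $N$ trivial.

Now suppose $h\not\equiv0$. Let $W$ be the locally elliptic radical of $G$ and let $Y=W\backslash X_S$. The group $G/W$ acts properly and transitively on $Y$. Directed paths in $Y$ lift to $X_S$, so $Y$ has subexponential forward growth. Since $G/W$ has trivial radical, it is unimodular by Proposition~\ref{prop:main}. Thus $Y$ is Eulerian. It remains to exclude the possibility that its balls have size at most $Cn$ for all radii $n\ge1$.

Assume that they do. The homomorphism $h$ vanishes on compact subgroups, hence on $UW$. It therefore defines a function on the vertices of $Y$ by $h(g\bar o)=h(g)$, where $\bar o=Wo$. Choose $t$ with $h(t)>0$, and put
\[A=\{y\mid 0\le h(y)<h(t)\},\qquad e=\dist(\bar o,t\bar o).\]
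The translates $t^iA$ are disjoint. If $A$ contains $k$ vertices within distance $\rho$ of $\bar o$, then the ball of radius $\rho+en$ contains at least $kn$ vertices. Letting $n\to\infty$ gives $k\le Ce$, so $A$ is finite.

It follows that $h(G)$ is discrete, and we rescale $h$ so that $h(G)=\Z$. Also, $K=\ker h$ has the finite orbit $K\bar o\subseteq A$. Hence $K/W$ is compact and $K$ is locally elliptic. Proposition~\ref{prop:linear} gives $b_o(n)=O(n)$, a contradiction.
\end{proof}

\section{The phase transition in oriented percolation}
We need to transfer percolation back to $X$ from the digraphs in Theorem~\ref{thm:structure}. The second comparison below is the directed form of \cite[Theorem 1]{BS96}.

\begin{Proposition}\label{prop:compare}
Let $X$ be a digraph of bounded degree.
\begin{enumerate}
\item Let $Y$ be a digraph of bounded degree on a subset of the vertices of $X$, and suppose that $d_X(x,y)$ is bounded over the arcs $x\to y$ of $Y$. If $\pc(Y)<1$, then $\pc(X)<1$.
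\item If $N\le\Aut(X)$, then $\pc(X)\le\pc(N\backslash X)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1) For each arc of $Y$ choose a shortest directed path in $X$ with the same ends. There are $\ell,k\ge1$ such that these paths have length at most $\ell$ and each arc of $X$ lies on at most $k$ of them. Give each arc of $X$ its own $k$ independent coins with success probability $q$, and open the arc if some coin succeeds. Assign different coins to the different paths through an arc, and open an arc of $Y$ if all the coins assigned to its path succeed. The arcs of $Y$ are then open independently, each with probability at least $q^\ell$, and an open arc of $Y$ gives an open path in $X$. Choosing $q<1$ with $q^\ell>\pc(Y)$ yields $\pc(X)\le1-(1-q)^k$.

(2) Explore the set of orbits reachable from $Nx_0$, testing one arc of $N\backslash X$ at a time. Keep a representative of each orbit reached, starting with $x_0$. To test an arc $Nx\to Ny$, where $x$ is a representative and $Ny$ has not been reached, use the state of one arc of $X$ from $x$ into $Ny$. If that arc is open, its head becomes the representative of $Ny$. No arc of $X$ is tested twice, so the exploration has the law of percolation on $N\backslash X$. Every representative is reached from $x_0$ by an open path in $X$.
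\end{proof}

For the first case of Theorem~\ref{thm:structure} we need the bound of Lyons \cite{Lyo95} for digraphs. We derive it by the method of Duminil-Copin and Tassion \cite{DT16}.

\begin{Proposition}\label{prop:exp}
If $Y$ is a transitive digraph and $\lambda=\lim b(n)^{1/n}>1$, then $\pc(Y)\le1/\lambda$.
\end{Proposition}
\begin{proof}
Let $1/\lambda<p<1$ and fix a vertex $o$. For a finite set $A\ni o$, put
\[\varphi_p(A)=p\sum_{\substack{x\to y\\ x\in A,\ y\notin A}}\Prob_p(o\text{ reaches }x\text{ inside }A).\]
We claim that $\varphi_p(A)\ge1$. Let $\chi_n=\sum_{d(o,z)\le n}p^{d(o,z)}$. If $z\notin A$ and a shortest path from $o$ to $z$ first leaves $A$ along $x\to y$, then
\[p^{d(o,z)}\le\Prob_p(o\text{ reaches }x\text{ inside }A)\cdot p\cdot p^{d(y,z)}.\]
Summing over $z$ and using transitivity gives $\chi_n\le|A|+\varphi_p(A)\chi_n$. The claim follows because $\chi_n\ge(p\lambda)^n\to\infty$.

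Let $B\ni o$ be finite, and let $u(p)$ be the probability that $o$ reaches the complement of $B$. Let $\mathcal A$ be the random set of vertices of $B$ that do not reach the complement. The event $\mathcal A=A$ is independent of the arcs with both ends in $A$. On this event, if $o$ reaches $x$ inside $A$, then every arc from $x$ that leaves $A$ is pivotal. By Russo's formula,
\[u'(p)\ge\sum_{A\ni o}\Prob_p(\mathcal A=A)\,\varphi_p(A)\ge1-u(p).\]
Thus $u(p)\ge1-e^{-(p-1/\lambda)}>0$, uniformly in $B$.
\end{proof}

The second case rests on counting cutsets. In an infinite connected multigraph, call a set of vertices \emph{solid} if it is finite and connected and all components of its complement are infinite. The following result and its proof are due to Easo, Severo and Tassion \cite{EST24}. We include the proof because Theorem~\ref{thm:gap} needs the constant.

\begin{Proposition}\label{prop:count}
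Let $0<q<1$ and $\theta>0$. Suppose that in undirected bond percolation with parameter $q$ on a connected locally finite multigraph, each vertex lies in an infinite cluster with probability at least $\theta$. Then each vertex $o$ lies in at most $\kappa^n$ solid sets $A$ with $|\partial A|=n$, where
\[\kappa=\kappa(q,\theta)=\Big(\frac{2}{q\theta}\Big)^{2/\theta}\frac{2}{\theta(1-q)}.\]
\end{Proposition}
\begin{proof}
Fix such a set $A$, and let $T$ be the set of its vertices incident with $\partial A$, so $|T|\le n$. Write $\leftrightarrow$ for connection by an open undirected path inside $A$. Then $\Prob(v\leftrightarrow T)\ge\theta$ for all $v\in A$.

Set $x_1=o$ and $F_i=\{x_1,\ldots,x_i\}$. As long as some $v\in A$ has $\Prob(v\leftrightarrow F_i)<\theta/2$, choose such a vertex $x_{i+1}$ adjacent to a vertex of $A$ for which this probability is at least $\theta/2$. This is possible since $A$ is connected. By the Harris inequality, $\Prob(x_{i+1}\leftrightarrow F_i)\ge q\theta/2$. Suppose the process stops at $F_k$. For each $i$, with probability at least $\theta/2$ the vertex $x_i$ is connected to $T$ and to no earlier $x_j$. At most $|T|$ of these events can occur together, so $k\le2n/\theta$.

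Let $E_A$ be the event that $o\leftrightarrow v$ for all $v\in T$ and that all edges of $\partial A$ are closed. By the Harris inequality and independence,
\[\Prob(E_A)\ge(q\theta/2)^{k}(\theta/2)^n(1-q)^n\ge\kappa^{-n}.\]
On $E_A$, the cluster $C$ of $o$ satisfies $T\subseteq C\subseteq A$. So $A$ is the union of $C$ and the finite components of the complement of $C$. The events $E_A$ are therefore disjoint, and the bound follows.
\end{proof}

\begin{Proposition}\label{prop:euler}
If $Y$ is an Eulerian digraph whose underlying multigraph satisfies the hypothesis of Proposition~\ref{prop:count}, then $\pc(Y)\le1-(3\kappa)^{-2}$.
\end{Proposition}
\begin{proof}
Suppose that the set $C$ of vertices reached from $o$ by open directed paths is finite. Adding the finite components of its complement gives a solid set $A$. Every arc leaving $A$ has its tail in $C$, so it is closed. Since $Y$ is Eulerian, exactly half of the arcs in $\partial A$ leave $A$. For $1-p=(3\kappa)^{-2}$ we obtain
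\[\Prob_p(C\text{ is finite})\le\sum_{n\ge1}\kappa^n(1-p)^{n/2}=\frac12.\qedhere\]
\end{proof}

We now prove a slightly more general form of Theorem~\ref{thm:main}. The theorem itself follows by passing to a connected component.

\begin{Theorem}\label{thm:irreducible}
Let $X$ be a connected irreducible quasi-transitive digraph and let $o$ be a vertex. Then $\pc(X)<1$ if and only if $b_o(n)/n$ is unbounded.
\end{Theorem}
\begin{proof}
Suppose $b_o(n)/n$ is unbounded, and take $S$ from Theorem~\ref{thm:structure}. In case (1), $\pc(X_S)<1$ by Proposition~\ref{prop:exp}. In case (2) we use the theorem of \cite{DGRSY20}: undirected bond percolation has $p_c<1$ on every connected, locally finite, quasi-transitive graph of superlinear growth. By transitivity, $N\backslash X_S$ then satisfies the hypothesis of Proposition~\ref{prop:count}. Propositions~\ref{prop:euler} and~\ref{prop:compare}(2) again give $\pc(X_S)<1$. In both cases $\pc(X)<1$ by Proposition~\ref{prop:compare}(1).

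Conversely, suppose $b_o(n)\le Cn$ for $n\ge1$, and let $0<p<1$. Infinitely many of the spheres $\{x\mid d(o,x)=n\}$ have at most $2C$ vertices. The sets of arcs with tails in these spheres are disjoint and of bounded size, so almost surely one of them is entirely closed. Since $d(o,\cdot)$ increases by at most $1$ along an arc, $o$ almost surely reaches only finitely many vertices. Every vertex has a translate in $D(o)$, so by the Harris inequality the same holds for every vertex. Thus $\pc(X)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By \cite{PS23} and \cite{DGRSY20}, there is an absolute constant $\varepsilon_0\in(0,1)$ such that $p_c\le1-\varepsilon_0$ for every undirected Cayley graph of a finitely generated group that is not virtually cyclic. By \cite{DT16}, on a transitive graph with $p_c=1-e^{-\beta_c}$, a vertex lies in an infinite cluster with probability at least $(\beta-\beta_c)/\beta$ at parameter $1-e^{-\beta}$, for $\beta>\beta_c$. Hence the hypothesis of Proposition~\ref{prop:count} holds with $q=1-\varepsilon_0^2$ and $\theta=1/2$. Cayley digraphs are Eulerian, so Proposition~\ref{prop:euler} gives the result with $\varepsilon=(3\kappa(q,1/2))^{-2}$.
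\end{proof}

Irreducibility cannot be dropped from Theorem~\ref{thm:irreducible}. Take two copies of $\Z^2$, with arcs pointing east in the first and north in the second, and add an arc from each vertex of the first copy to its counterpart in the second. The forward growth from the first copy is quadratic, but $\pc=1$.

To treat a general quasi-transitive digraph, call two orbits equivalent if there are directed paths from each to the other. A \emph{piece} is a connected component of the subdigraph induced on the union of an equivalence class of orbits.

\begin{Corollary}\label{cor:quasi}
A connected quasi-transitive digraph has $\pc<1$ if and only if $b_x(n)/n$, computed within the piece containing $x$, is unbounded for some vertex $x$.
\end{Corollary}
\begin{proof}
A directed path never returns to a class it has left, so an infinite directed path eventually stays in one piece. There are countably many pieces. Hence $\pc<1$ if and only if some piece has $\pc<1$. An automorphism that sends one vertex of a piece to another preserves that piece. So each piece is quasi-transitive and irreducible, and Theorem~\ref{thm:irreducible} applies to it.
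\end{proof}

\begin{Corollary}
Let $M$ be a cancellative monoid generated by a finite set $S$. The digraph with arcs $x\to xs$ has $\pc<1$ if and only if $|(S\cup\{1\})^n|/n$ is unbounded.
\end{Corollary}
\begin{proof}
The digraph has bounded degree by cancellativity. If $aM\cap bM=\varnothing$ for some $a,b\in M$, then $a$ and $b$ freely generate a submonoid. The growth is then exponential, and $\pc<1$ by Proposition~\ref{prop:compare}(1), applied to a binary tree. Otherwise, Ore's theorem embeds $M$ in a group generated by $S$. The digraph of $M$ is the one induced on $D(1)$ in the Cayley digraph of this group. The two digraphs have the same threshold, so Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
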